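# Sharp boundary traces for Berezin spaces, and the sharp Hardy–Littlewood–Sobolev inequality on Stiefel manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $1\le p<q$ and $W=\{1,\dots,p-1\}\cup(p-1,\infty)$. For $\alpha\in W$, the Berezin space $H_\alpha$ is the Hilbert space of holomorphic functions on the complex $p\times q$ matrix ball with reproducing kernel $\det(1-zw^*)^{-\alpha}$. The boundary of the real matrix ball is the union of the $\mathrm O(p,q)$-orbits
$$M_r=\{z \text{ real}:\ \|z\|\le1,\ \operatorname{rank}(1-zz^t)=r\},\qquad 0\le r<p .$$

### Previous results

Neretin and Olshanskii [NO] constructed traces on $M_0$ for $\alpha<(q-2p+1)/2$. Neretin [N1, Theorems 3.2 and 3.7] proved that derivatives of order $k$ have traces in $L^1_{\rm loc}(M_r)$ when
$$\alpha+2k<(q-p)/2+r .$$
See also the survey [N3]. In [N4, §4.5], for the analogous $\mathrm U(p,q)$ problem, he left open whether bounds obtained by this method are best possible. Later work gave the Plancherel formula for $H_\alpha$ [N2] and realized complementary series on $M_0$ as discrete components of $H_\alpha$ [Z]. To my knowledge, the optimal integrability of the traces has not been determined for $p\ge2$.

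For $p=1$, the optimal trace inequality is equivalent to Lieb's sharp Hardy–Littlewood–Sobolev (HLS) inequality on the sphere [L]. Sharp HLS inequalities on the other rank-one boundaries are due to Frank and Lieb [FL] and, in restricted ranges, to Christ, Liu and Zhang [CLZ]. I know of no such result for $\mathrm O(p,q)$ with $p\ge2$.

### Notation

Let $S_N=\{Z\in\mathbb R^{p\times N}:ZZ^t=1\}$ be the Stiefel manifold, with invariant probability measure $\sigma$. Write points of $S_{q+r}$ as $Z=(z,z')$, where $z$ has $q$ columns. Let $m_r$ be the image of $\sigma$ under $Z\mapsto z$. Over $M_r$ this map is a principal $\mathrm O(r)$-bundle whose total space is open and of full measure. So $m_r$ is a probability measure on $M_r$ with smooth positive density.

Under $\mathrm U(p)\times \mathrm U(q)$, polynomials in $z$ decompose as $\bigoplus\mathcal P_\lambda$, over partitions with $\operatorname{len}\lambda\le p$. The space $\mathcal P_\lambda$ is generated by $\Delta_\lambda=\prod_j\Delta_j^{\lambda_j-\lambda_{j+1}}$, where $\Delta_j$ is the leading $j\times j$ minor. A box $\square=(i,j)$ has content $c(\square)=j-i$, and we put $(\alpha)_\lambda=\prod_{\square\in\lambda}(\alpha+c(\square))$.

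By [FK], $H_\alpha$ is the orthogonal sum of the $\mathcal P_\lambda$ with $(\alpha)_\lambda>0$, and
$$\|F\|_\alpha^2=\|F\|_{\rm Fock}^2/(\alpha)_\lambda\qquad(F\in\mathcal P_\lambda). \tag{1}$$

### New results

**Theorem 1.** Let $\alpha\in W$, $0\le r<p$, $1\le s\le\infty$ and $(\alpha)_\lambda>0$. The following are equivalent.

1. For every $Q\in\mathcal P_\lambda$, the map $F\mapsto Q(\partial)F|_{M_r}$ extends from polynomials to a bounded map $H_\alpha\to L^s(M_r,m_r)$.
2. The same holds with target $L^s_{\rm loc}(M_r)$.
3. $\displaystyle \alpha+2\lambda_1<\frac{q-p}2+r\quad\text{and}\quad s\le\frac{q+r-1}{\alpha+2\lambda_1}.$

If the first inequality in 3 fails, then some $Q\in\mathcal P_\lambda$ has no continuous trace even in distributions.

For $\lambda=\varnothing$, Neretin's $L^1_{\rm loc}$ is replaced by the global endpoint space $L^{(q+r-1)/\alpha}$, and neither the range of $\alpha$ nor the exponent can be improved. For derivatives, the order $|\lambda|$ is replaced by $\lambda_1$. For example, the operator $\Delta_p(\partial)^k$, of order $pk$, requires only $\alpha+2k<(q-p)/2+r$.

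On the compact orbit we also find the best constant. Put
$$c_N(\alpha)=\prod_{j=1}^p\frac{2^{-\alpha}\,\Gamma(N-j)\,\Gamma(\frac{N-j}2-\alpha)}{\Gamma(\frac{N-j}2)\,\Gamma(N-j-\alpha)} .$$

**Theorem 2.** Let $\alpha\in W$, $\alpha<(q-p)/2$ and $\beta=q-1-\alpha$. Then
$$\iint_{S_q\times S_q}\frac{f(Z)\overline{f(U)}}{\det(1-ZU^t)^{\alpha}}\,d\sigma\,d\sigma\le c_q(\alpha)\,\|f\|^2_{(q-1)/\beta}. \tag{2}$$
Equality holds exactly for $f(Z)=C\det(1-Zw^t)^{-\beta}$, with $w$ real and $\|w\|<1$. Moreover,
$$\|F\|^2_{L^{(q-1)/\alpha}(M_0)}\le c_q(\alpha)\,\|F\|_\alpha^2 . \tag{3}$$
Equality holds exactly for $F(z)=\int\det(1-zU^t)^{-\alpha}f(U)\,d\sigma(U)$ with $f$ as above.

Sections 2–4 prove Theorem 1 by lifting $M_r$ to $S_{q+r}$. Sections 5–6 prove Theorem 2 using the second-variation method of Frank and Lieb [FL], in the subcritical form of Hang and Wang [HW]. The new ingredient that makes this method work in higher rank is Lemma 6.

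## 2. The intertwining operator

Let $N>p$, $n=N-1$ and $\beta=n-\alpha$. For $g=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in \mathrm O(p,N)$, put
$$Z^g=(a+Zc)^{-1}(b+Zd),\qquad j(g,Z)=|\det(a+Zc)|,\qquad T_\gamma(g)f(Z)=j(g,Z)^{-\gamma}f(Z^g).$$
Then $j(gh,Z)=j(g,Z)j(h,Z^g)$, and
$$\det(1-Z^g(U^g)^t)=\frac{\det(1-ZU^t)}{j(g,Z)\,j(g,U)}. \tag{4}$$

We use the following classical facts about $\mathrm O(N)$.

- Its irreducible modules $V_\mu$ are of real type. They are indexed by the admissible partitions, those whose first two columns have total length at most $N$.
- For $j<N$, the module $V_\mu$ has a nonzero $\mathrm O(N-j)$-fixed vector if and only if $\operatorname{len}\mu\le j$.
- $V_\mu\otimes\mathbb R^N=\bigoplus V_\tau$, without multiplicity, over admissible $\tau=\mu\pm\square$.
- Let $L_{ab}$ be the action of $E_{ab}=e_ae_b^t-e_be_a^t$. The Casimir operator $\mathcal C=-\sum_{a<b}L_{ab}^2$ acts on $V_\mu$ by $\mathcal C_\mu=\sum_{\square\in\mu}(n+2c(\square))$.

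Thus $L^2(S_N)=\bigoplus_{\operatorname{len}\mu\le p}L^2_\mu$, with finite-dimensional isotypic components. Set
$$c_{\tau\mu}=\tfrac12(\mathcal C_\tau-\mathcal C_\mu-n)=\begin{cases}c(\square),&\tau=\mu+\square,\\-n-c(\square),&\tau=\mu-\square.\end{cases}$$

Define $A_\alpha$ to act on $L_\mu^2$ by the rational function $a_\mu=(\alpha)_\mu/(\beta)_\mu$. For $\tau=\mu\pm\square$,
$$a_\tau(\beta+c_{\tau\mu})=a_\mu(\alpha+c_{\tau\mu}). \tag{5}$$

The next lemma uses two standard tools, the spectrum-generating method [BOO] and Stein interpolation.

**Lemma 3.**

(a) $\int T_n(g)f\,d\sigma=\int f\,d\sigma$.

(b) For $\operatorname{Re}\alpha\le n/2$, the operator $A_\alpha$ is a contraction on $L^2$, and $A_\alpha T_\beta(g)=T_\alpha(g)A_\alpha$.

(c) For $\operatorname{Re}\alpha<(N-p)/2$, the operator $B_\alpha$ with kernel $\det(1-ZU^t)^{-\alpha}$ equals $c_N(\alpha)A_\alpha$.

(d) For $0<\alpha<n/2$, the operator $A_\alpha$ is bounded from $L^{n/\beta}$ to $L^{n/\alpha}$. If also $\alpha\in W$ and $\beta>p-1$, then $A_\alpha\ge0$.

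*Proof.* For $X\in\mathbb R^{p\times N}$, let $\omega_X=\operatorname{tr}ZX^t$. The element $\begin{pmatrix}0&X\\X^t&0\end{pmatrix}$ acts by $dT_\gamma(X)=Y_X-\gamma\omega_X$, where $Y_X$ is the vector field $X-ZX^tZ$. Since $\sum_{a<b}(L_{ab}\omega_X)L_{ab}=Y_X$, we have $[\mathcal C,\omega_X]=n\omega_X-2Y_X$. Integration gives $\int dT_n(X)f=0$, which proves (a). We also obtain
$$(dT_\gamma(X)f)_\tau=-(\gamma+c_{\tau\mu})(\omega_Xf)_\tau\qquad(f\in L^2_\mu). \tag{6}$$
By (5) and (6), $A_\alpha\, dT_\beta(X)=dT_\alpha(X)A_\alpha$ on polynomials.

If $c>-n/2$, the factor $(\alpha+c)/(\beta+c)$ is holomorphic and of modulus at most $1$ for $\operatorname{Re}\alpha\le n/2$. In an admissible partition, boxes with $c\le-n/2$ lie in the first column. A box with $c=-n/2$ contributes $-1$. The factor of a box with $c<-n/2$ cancels that of the first-column box with content $-n-c$. Hence $|a_\mu|\le1$.

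By [N1, Propositions 2.3 and 2.4], for fixed $U$ the function $\det(1-ZU^t)$ is distributed as $\prod_{j=1}^p(1-x_j)$. Here the $x_j$ are independent, and $x_j$ is the first coordinate of a uniform point on the sphere of dimension $N-j$. So for $\operatorname{Re}\alpha<(N-p)/2$, the operator $B_\alpha$ is bounded on $L^2$ and $B_\alpha1=c_N(\alpha)$. By (4) and (a), $B_\alpha T_\beta=T_\alpha B_\alpha$.

The polynomials annihilated by $B_\alpha-c_N(\alpha)A_\alpha$ therefore form a space that contains $1$ and is stable under $\mathrm O(N)$ and all $dT_\beta(X)$. For nonreal $\alpha$, (6) shows that this space is stable under multiplication by every $\omega_X$, so it contains all polynomials. Real $\alpha$ follow by continuity. This proves (c), and analytic continuation completes (b).

By (c) and Stirling's formula, $\|A_{iy}\|_{L^1\to L^\infty}\le|c_N(iy)|^{-1}$ grows at most polynomially in $y$. Stein interpolation with the line $\operatorname{Re}\alpha=n/2$ gives the bound in (d). Positivity follows from $(\alpha)_\mu\ge0$ and $(\beta)_\mu>0$. ∎

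## 3. The endpoint trace estimate

**Proposition 4.** Let $\alpha\in W$ and $\alpha<(q-p)/2+r$. For $F\in H_\alpha$, the functions $F(\theta z)$ converge in $L^{(q+r-1)/\alpha}(m_r)$ as $\theta\uparrow1$. The limit has norm at most $C\|F\|_\alpha$.

*Proof.* Take $N=q+r$. Then $\alpha<n/2$ and $\beta>(p+q)/2-1>p-1$. So Lemma 3(d) applies, even when the integral defining $B_\alpha$ diverges.

**Step 1: reduction to positive definiteness.** Let $G=\mathrm O(p,q)\subset \mathrm O(p,N)$ and $K=\mathrm O(p)\times \mathrm O(q)$. The map $Z\mapsto z$ is $G$-equivariant and preserves the cocycle $j$. The representation $T_\alpha$ of $G$ is unitary on $H_\alpha$. The vectors $T_\alpha(g)1$ are the normalized kernel functions at real points, and their span is dense. Put
$$\psi(g)=\langle T_\alpha(g)1,1\rangle_\alpha=|\det a|^{-\alpha},\qquad \varphi(g)=\int T_\alpha(g)1\,dm_r .$$

Let $F=\sum c_iT_\alpha(g_i)1$ be a finite sum, and put $f=\sum c_iT_\beta(g_i)1$. On $S_N$ we have $F=A_\alpha f$. Cauchy–Schwarz for the form $\langle A_\alpha\cdot,\cdot\rangle$ and Lemma 3 give
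$$\|F\|^2_{L^{n/\alpha}(m_r)}\le C\langle A_\alpha f,f\rangle=C\sum c_i\bar c_j\,\varphi(g_j^{-1}g_i).$$
On the other hand, $\|F\|_\alpha^2=\sum c_i\bar c_j\,\psi(g_j^{-1}g_i)$. So the estimate holds for such $F$ if $C_0\psi-\varphi$ is positive definite for some $C_0$.

**Step 2: a spherical majorant.** Identify $K\backslash G$ with the real ball by $g\mapsto0^g$. Write the singular values of a point as $\tanh t_1\ge\dots\ge\tanh t_p$. Then $\psi=\prod\cosh^{-\alpha}t_j$.

Let $\rho_j=(p+q)/2-j$. For $\xi_1>\dots>\xi_p>0$, the spherical function $\Psi$ with real parameter $\xi$ satisfies
$$\Psi\asymp\exp\sum_j(\xi_j-\rho_j)t_j$$
on the closed Weyl chamber [NPP, §3].

Put $h=p-r$ and choose $\xi_j=\rho_j-\alpha$ for $j\le h$. Our hypothesis says precisely that $\xi_h>0$. For $1\le i\le r$, choose $\xi_{h+i}=\xi_h-i\epsilon$, where $\epsilon=\min(1,\xi_h/p)$. Then
$$\Psi/\psi\asymp\exp\sum_{i=1}^r i(1-\epsilon)t_{h+i}. \tag{7}$$
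In particular, $\psi\le C\Psi$.

Let $y_1\le\dots\le y_r$ be the singular values of $z'$. Since $zz^t+z'z'^t=1$, we have $e^{t_{h+i}(\theta z)}\le2/y_i$ for $0<\theta<1$. Hence $(\Psi/\psi)(\theta z)\le C\prod y_i^{-i}$.

The matrix $z'$ is a $p\times r$ corner of a Haar orthogonal matrix. Its density is proportional to $\det(1-z'^tz')^{(q-p-1)/2}$ [E, Chapter 7], and so is bounded. In singular values, Lebesgue measure has density proportional to
$$\prod_i y_i^{h}\prod_{i<j}(y_j^2-y_i^2)\le\prod_i y_i^{h+2(i-1)}.$$
As $h+2(i-1)\ge i$, it follows that
$$C_0:=\sup_{0<\theta<1}\int(\Psi/\psi)(\theta z)\,dm_r(z)<\infty. \tag{8}$$

**Step 3: a spectral radius bound.** Lift the image of $m_r$ under $z\mapsto\theta z$ to a left $K$-invariant measure on $G$, and multiply it by $1/\psi$. The result $\eta_\theta$ is positive, compactly supported and $K$-biinvariant. Set $\mathcal M_\theta u(g)=\int u(xg)\,d\eta_\theta(x)$. Since $\psi(xg)=\psi(x)\,(T_\alpha(g)1)(0^x)$,
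$$\mathcal M_\theta\psi(g)=\int (T_\alpha(g)1)(\theta z)\,dm_r(z)\longrightarrow\varphi(g)\qquad(\theta\uparrow1).$$

Every spherical function $\chi$ satisfies $\mathcal M_\theta\chi=\hat\eta_\theta(\chi)\chi$, where $\hat\eta_\theta(\chi)=\int\chi\,d\eta_\theta$. By (8), $\hat\eta_\theta(\Psi)\le C_0$.

By the Bochner–Godement theorem, $\psi=\int\chi\,d\pi(\chi)$ for a probability measure $\pi$ on the positive definite spherical functions. These functions are real, because $g^{-1}\in KgK$. For every $k$,
$$\int\hat\eta_\theta(\chi)^{2k}\,d\pi=\mathcal M_\theta^{2k}\psi(e)\le C\,\mathcal M_\theta^{2k}\Psi(e)\le C\,C_0^{2k}.$$
Thus $|\hat\eta_\theta|\le C_0$ almost everywhere with respect to $\pi$. So $C_0\psi-\mathcal M_\theta\psi$ is positive definite, and so is its limit $C_0\psi-\varphi$.

Finally, $F\mapsto F(\theta\,\cdot)$ is a contraction on $H_\alpha$ that preserves the span of the real kernel functions. It is also continuous from $H_\alpha$ to the continuous functions on the closed ball. The estimate therefore extends to $F(\theta\,\cdot)$ for every $F\in H_\alpha$, uniformly in $\theta$. Convergence follows from the density of polynomials. ∎

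## 4. Proof of Theorem 1

Choose a Fock-orthonormal basis $Q_i$ of $\mathcal P_\lambda$ with real coefficients, and put $D_\lambda=\sum_iQ_i(z)Q_i(\partial)$. By the higher Capelli identity [OO], $D_\lambda$ acts on $\mathcal P_\kappa$ by a positive constant, depending only on $\lambda$, times the shifted Schur function
$$s_\lambda^*(\kappa)=\sum_T\prod_{\square\in\lambda}\bigl(\kappa_{T(\square)}-c(\square)\bigr).$$
The sum is over reverse semistandard tableaux, and $s^*_\lambda(\kappa)>0$ when $\lambda\subset\kappa$.

As a polynomial in $\kappa_1$, this function has degree at most $\lambda_1$. The coefficient of $\kappa_1^{\lambda_1}$ is $s^*_{(\lambda_2,\lambda_3,\dots)}(\kappa_2,\kappa_3,\dots)$, since the entries $1$ must then fill the bottom box of every column. Hence, with $\kappa_j\ge\lambda_j$ fixed for $j\ge2$,
$$s^*_\lambda(\kappa)\asymp\kappa_1^{\lambda_1}\qquad(\kappa_1\to\infty). \tag{9}$$

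### Sufficiency

**Lemma 5.** For $\alpha\in W$ and $Q\in\mathcal P_\lambda$, the operator $Q(\partial)$ is bounded from $H_\alpha$ to $H_{\alpha+2\lambda_1}$.

*Proof.* The polynomial $\Delta_\lambda$ is a product of $\lambda_1$ minors, and its $\mathrm U(p)\times \mathrm U(q)$-translates span $\mathcal P_\lambda$. So it suffices to bound $\Delta_j(\partial):H_\alpha\to H_{\alpha+2}$.

Let $F\in\mathcal P_\kappa$ with $(\alpha)_\kappa>0$. The eigenvalue of $D_{(1^j)}$ has degree at most one in each $\kappa_i$, so
$$\|\Delta_j(\partial)F\|^2_{\rm Fock}\le C\prod_i(1+\kappa_i)\,\|F\|^2_{\rm Fock}.$$
By Pieri's rule, the components of $\Delta_j(\partial)F$ lie in spaces $\mathcal P_\nu$ with $\kappa_i-\nu_i\in\{0,1\}$.

If $\kappa_i>0$, then $x=\alpha-i+1>0$, and row $i$ contributes at most $x(x+1)/(x+\kappa_i)$ to the ratio $(\alpha)_\kappa/(\alpha+2)_\nu$. This ratio is therefore at most $C\prod(1+\kappa_i)^{-1}$. Each $\nu$ arises from at most $2^p$ partitions $\kappa$, so (1) proves the lemma. ∎

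Lemma 5 and Proposition 4, applied with $\alpha+2\lambda_1\in W$, give $3\Rightarrow1$. The implication $1\Rightarrow2$ is immediate.

### Necessity

Put $k=\lambda_1$, $h=p-r$ and $n=q+r-1$. Let $z_0\in M_r$ be the diagonal matrix whose first $h$ diagonal entries are $1$ and whose other diagonal entries are $1/2$. Choose a compact neighbourhood $\mathcal U\subset M_r$ of $z_0$ on which $zz^t\ge c$ and $|\Delta_\lambda|\ge c$, for some $c>0$.

**The range of $\alpha$.** Let $\phi_\kappa(x)=\int_{\mathrm O(p)}\Delta_\kappa(axa^t)\,da$ be the normalized zonal polynomial. The $K$-invariants of $\mathcal P_{2\kappa}$ are spanned by $\phi_\kappa(zz^t)$. James's expansion [J] reads
$$\int_K e^{\operatorname{tr}(azbw^t)}\,da\,db=\sum_\kappa\frac{[p/2]_\kappa}{H(2\kappa)\,[q/2]_\kappa}\,\phi_\kappa(zz^t)\,\phi_\kappa(ww^t).$$
Here $H$ is the product of hook lengths, and $[x]_\kappa=\prod_i(x-\frac{i-1}2)_{\kappa_i}$. The left side is the Fock reproducing kernel of the $K$-invariants. So the coefficients are the reciprocals of the squared Fock norms.

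Take $\kappa=(d,\lambda_2,\dots,\lambda_p)$ with $d$ large, and put $F_d=\phi_\kappa(zz^t)$. Since $H(2\kappa)\asymp(2d)!$, formula (1) gives
$$\|F_d\|^2_\alpha\asymp d^{(q-p)/2+1-\alpha}.$$
On $\mathcal U$, the matrix $zz^t$ has $h$ eigenvalues equal to $1$. Therefore
$$F_d\ge c'\int_{|v|=1}(v_1^2+\dots+v_h^2)^d\,dv=c'\frac{(h/2)_d}{(p/2)_d}\asymp d^{-r/2}\quad\text{on }\mathcal U .$$

Suppose every $Q(\partial)$ with $Q\in\mathcal P_\lambda$ has a continuous distributional trace. Let $\zeta\ge0$ be a nonzero smooth function supported in $\mathcal U$. Then $F\mapsto\int\zeta\, D_\lambda F\,dm_r$ is bounded on $H_\alpha$. By (9), its value at $F_d$ is at least $c''d^{k-r/2}$. The $F_d$ are orthogonal, so Bessel's inequality gives
$$\sum_d d^{\,\alpha+2k-r-(q-p)/2-1}<\infty .$$
This forces $\alpha+2k<(q-p)/2+r$.

**The exponent.** For large $D$, take $F=\sum_{d=D}^{2D}z_{11}^{d-k}\Delta_\lambda$. The $d$-th term belongs to $\mathcal P_{(d,\lambda_2,\dots)}$. Expanding it in monomials shows that its squared Fock norm is $O(d!)$. Thus $\|F\|_\alpha\le CD^{1-\alpha/2}$.

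By (9), $|D_\lambda F|\ge cD^{k+1}$ on $\mathcal U\cap\{z_{11}>1-1/D\}$. This set has measure at least $cD^{-n/2}$, because the first-row map from $S_{q+r}$ to the $n$-sphere is a submersion. Statement 2 therefore implies
$$D^{k+1-n/(2s)}\le CD^{1-\alpha/2}$$
for all large $D$. Hence $s\le n/(\alpha+2k)$, and Theorem 1 is proved. ∎

## 5. A resolvent inequality

Return to the setting of Section 2, and assume
$$\alpha\in W,\qquad \beta=n-\alpha>\max(\alpha,p). \tag{10}$$
Let $V=V_\mu$ be real, with $\mu\ne\varnothing$, $\operatorname{len}\mu\le p$ and $(\alpha)_\mu>0$.

Write operators on $V\otimes\mathbb R^N$ as matrices, by $X(v\otimes e_b)=\sum_aX_{ab}v\otimes e_a$. Put
$$\Omega=-\sum_{a<b}L_{ab}\otimes E_{ab},\qquad\text{so that}\qquad\Omega_{ab}=L_{ba}.$$
This operator acts on $V_\tau$ by $c_{\tau\mu}$. So $\beta+\Omega$ is invertible: it is positive when a box is added, and equals $-(\alpha+c(\square))<0$ when a box is removed.

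Fix a unit vector $v\in V^{\mathrm O(N-p)}$, and write
$$[X]=\frac1p\sum_{a\le p}\langle X_{aa}v,v\rangle .$$

**Lemma 6.** We have $\beta\,[(\beta+\Omega)^{-1}]\le1-\delta_0$, where $\delta_0=\dfrac{1/p-1/\beta}{1+n^2}>0$.

The proof uses noncommutative Pfaffians. Their sums of squares are the Capelli elements studied in [MN, IU]. We derive all the identities we need.

*Proof.* **Step 1: Pfaffians.** Let $\varepsilon_a$ and $\iota_a=\varepsilon_a^*$ be exterior multiplication and contraction by $e_a$ on $\Lambda=\Lambda\mathbb R^N$. Define
$$\Theta=\tfrac12\sum_{a,b}L_{ab}\varepsilon_a\varepsilon_b,\qquad \Phi_k:V\to V\otimes\Lambda^{2k},\quad \Phi_ku=\frac{\Theta^k(u\otimes1)}{k!}.$$
The map $\Phi_k$ is equivariant, so $\Phi_k^*\Phi_k$ is a scalar $C_k\ge0$. We have $C_0=1$. Also $C_1=\mathcal C_\mu$ is a positive integer, because $\mathrm{SO}(N)$ acts nontrivially on $V$. Let $\ell\ge1$ be the largest $k$ with $C_k>0$.

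Define equivariant maps on $V\otimes\mathbb R^N$ by
$$E_k(u\otimes e_a)=\varepsilon_a\Phi_ku,\qquad I_k(u\otimes e_a)=\iota_a\Phi_ku,\qquad P_k=E_k^*E_k .$$
Put $\vartheta_a=[\iota_a,\Theta]=\sum_bL_{ab}\varepsilon_b$. The commutation relations of $\mathfrak{so}(N)$ give $\vartheta_a\Theta=\Theta(\vartheta_a+2\varepsilon_a)$. Hence
$$[\iota_a,\Theta^{k+1}]=(k+1)\Theta^k(\vartheta_a+k\varepsilon_a),$$
which says that $I_{k+1}=E_k(\Omega+k)$. Consequently
$$\Sigma_k:=P_k(\Omega+k)=E_k^*I_{k+1}$$
has entries $\Phi_k^*\iota_a\iota_b\Phi_{k+1}$, which are antisymmetric in $a,b$. In particular,
$$[\Sigma_k]=0,\qquad \Sigma_\ell=0. \tag{11}$$

**Step 2: a recursion.** We claim that $P_0=1$ and
$$P_k=C_k-\Sigma_{k-1}(\Omega+n-k)\qquad(k\ge1). \tag{12}$$
Write $\Sigma=\Sigma_{k-1}$. The relation $\iota_a\varepsilon_b+\varepsilon_b\iota_a=\delta_{ab}$ gives
$$(P_k)_{ab}=\delta_{ab}C_k-(I_k^*I_k)_{ba},$$
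and Step 1 gives $I_k^*I_k=(\Omega+k-1)\Sigma$. Equivariance of $\Sigma$ means that
$$[L_{cd},\Sigma_{ab}]=\delta_{ad}\Sigma_{cb}-\delta_{ac}\Sigma_{db}+\delta_{db}\Sigma_{ac}-\delta_{cb}\Sigma_{ad}.$$
Together with antisymmetry, this yields $\sum_d[L_{bd},\Sigma_{ad}]=(N-2)\Sigma_{ab}$. Therefore
$$(\Omega\Sigma)_{ba}=\sum_dL_{bd}\Sigma_{ad}=(\Sigma\Omega)_{ab}+(N-2)\Sigma_{ab}.$$
Since $\Sigma_{ba}=-\Sigma_{ab}$, we obtain (12). In particular, every $P_k$ is a polynomial in $\Omega$.

**Step 3: use of the fixed vector.** On an $\mathrm O(N-p)$-fixed vector of $V\otimes\Lambda$, the operator $L_{ij}$ with $i,j>p$ acts as $-(\varepsilon_i\iota_j-\varepsilon_j\iota_i)$. So $L_{ij}\varepsilon_i\varepsilon_j$ annihilates such a vector.

Each $\Theta^j(v\otimes1)$ is fixed. In computing $\Phi_kv$, we may therefore drop all terms of $\Theta$ with both indices greater than $p$. It follows that every exterior monomial in $\Phi_kv$ contains at least $k$ of the vectors $e_1,\dots,e_p$. Hence $\ell\le p$, and
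$$x_k:=[P_k]=\frac1p\sum_{a\le p}\|\varepsilon_a\Phi_kv\|^2\le\Bigl(1-\frac kp\Bigr)C_k. \tag{13}$$
The same argument with an $\mathrm O(N-\operatorname{len}\mu)$-fixed vector gives $\ell\le\operatorname{len}\mu$.

**Step 4: the case $\alpha\ge\ell$.** Put $R=(\beta+\Omega)^{-1}$, $y_k=[P_kR]$, $u_k=[\Sigma_kR]$ and $u_{-1}=0$. We have
$$(\Omega+k)R=1-(\beta-k)R,\qquad(\Omega+n-k)R=1+(\alpha-k)R.$$
So (11) and (12) give
$$u_k=x_k-(\beta-k)y_k,\qquad y_k=C_ky_0-(\alpha-k)u_{k-1}. \tag{14}$$
Eliminate $y_k$ and use $u_\ell=0$. With $w_k=\prod_{j=k+1}^\ell(\alpha-j)(\beta-j)\ge0$, we find
$$y_0=\frac{\sum_{k=0}^\ell w_kx_k}{\sum_{k=0}^\ell w_k(\beta-k)C_k}.$$
The denominator is positive, because $w_\ell C_\ell>0$. By (13),
$$1-\beta y_0\ \ge\ \frac{(\beta/p-1)\sum_k k\,w_kC_k}{\sum_k w_k(\beta-k)C_k}\ \ge\ \Bigl(\frac1p-\frac1\beta\Bigr)\frac{\sum_{k\ge1}w_kC_k}{\sum_{k\ge0}w_kC_k}.$$
Since $w_0=(\alpha-1)(\beta-1)w_1\le n^2w_1C_1$, the right side is at least $\delta_0$.

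**Step 5: the case $\alpha<\ell$.** Because $(\alpha)_\mu>0$ and $\ell\le\operatorname{len}\mu$, this case requires $\ell=p$ and $p-1<\alpha<p$. Then (10) gives $n\ge2p$.

The vectors $v\otimes e_a$ with $a\le p$ lie in the sum of the $V_\tau$ with $\operatorname{len}\tau\le p$. On that sum, each eigenvalue of $\Omega$ is either at least $1-p$ or at most $p-1-n$. Hence $y(\gamma)=[(n-\gamma+\Omega)^{-1}]$, with the inverse taken on that sum, is defined and increasing for $p-1<\gamma\le p$.

The identities (14) remain valid with $\alpha$ replaced by $p$, and then $y_p=C_p\,y(p)$. By (13), $P_p(v\otimes e_a)=0$ for $a\le p$, so $y_p=0$. Therefore $y(\alpha)\le y(p)=0$, which suffices because $\delta_0<1$. ∎

**Proposition 7.** Assume (10), and put $A=A_\alpha$ and $\delta=(\beta-\alpha)\delta_0/\beta$. For $f\in L^{n/\beta}(S_N)$,
$$\frac1p\sum_{a,j}\langle A(Z_{aj}f),Z_{aj}f\rangle\ \ge\ \frac\alpha\beta\langle Af,f\rangle+\delta\Bigl(\langle Af,f\rangle-\Bigl|\int f\,d\sigma\Bigr|^2\Bigr). \tag{15}$$

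*Proof.* All the forms are real, continuous and $\mathrm O(N)$-invariant. So we may assume that $f\in L^2_\mu$ is real. For $\mu=\varnothing$ there is equality, because $a_{(1)}=\alpha/\beta$ and $\sum Z_{aj}^2=p$. If $a_\mu=0$, the claim follows from $A\ge0$.

Otherwise, regard $Z$ as the first $p$ rows of $g\in \mathrm O(N)$, and write
$$f(g)=\sqrt{\dim V_\mu}\,\sum_i\langle v_i,gb_i\rangle .$$
Here $(b_i)$ is an orthonormal basis of $V_\mu$, each $v_i$ is $\mathrm O(N-p)$-fixed, and $\|f\|_2^2=\sum\|v_i\|^2$. Note that $Z_{aj}=\langle e_a,ge_j\rangle$.

Let $\Pi_\tau$ be the projection of $V_\mu\otimes\mathbb R^N$ onto $V_\tau$. Its partial trace over $\mathbb R^N$ is the scalar $\dim V_\tau/\dim V_\mu$. So Schur orthogonality gives
$$\sum_j\|(Z_{aj}f)_\tau\|_2^2=\sum_i\|\Pi_\tau(v_i\otimes e_a)\|^2 .$$
By (5), $a_\tau/a_\mu=1-(\beta-\alpha)/(\beta+c_{\tau\mu})$. Apply Lemma 6 to each nonzero $v_i$, after normalizing it. The left side of (15) is then at least $a_\mu(\alpha/\beta+\delta)\|f\|_2^2$, which is the right side. ∎

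## 6. Proof of Theorem 2

For $p=1$, inequality (2) and its equality cases are Lieb's theorem [L]. Let $p\ge2$ and $N=q$. Then $\alpha\ge1$, so $q>p+2$ and $\beta>(p+q)/2-1>p$. Thus (10) holds.

Put $A=A_\alpha$ and $t_0=n/\beta=1+\alpha/\beta$. By Lemma 3(c), inequality (2) is equivalent to
$$\langle Af,f\rangle\le\|f\|_{t_0}^2. \tag{16}$$
Both sides are invariant under $T_\beta(g)$. For $t_0\le t<2$, let
$$\Lambda_t=\sup\{\langle Af,f\rangle:\|f\|_t=1\}\ge1 .$$
Call a maximizer *balanced* if $\int Z_{aj}|f|^t\,d\sigma=0$ for all $a,j$.

**Second variation.** Let $f$ be a balanced maximizer and let $\omega=Z_{aj}$. For small real $\epsilon$,
$$\|(1+\epsilon\omega)f\|_t^2=1+(t-1)\epsilon^2\int\omega^2|f|^t+O(\epsilon^3).$$
Maximality gives $\langle A(\omega f),\omega f\rangle\le(t-1)\Lambda_t\int\omega^2|f|^t$. Summing over $a,j$ and applying (15), we obtain
$$\delta\Bigl(\Lambda_t-\Bigl|\int f\Bigr|^2\Bigr)\le(t-t_0)\Lambda_t. \tag{17}$$

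**The inequality.** We have $0\le a_\mu\le(\alpha)_{\mu_1}/(\beta)_{\mu_1}$, and this tends to $0$ as $|\mu|\to\infty$. So $A$ is compact on $L^2$. By Lemma 3(d) and Krasnosel'skii's interpolation theorem, $A:L^t\to L^{t'}$ is compact for $t_0<t<2$. Hence a maximizer $f$ exists for each such $t$.

Since the form $\langle Af,f\rangle$ is invariant, the function
$$g\longmapsto\|T_\beta(g^{-1})f\|_t^t=\int j(g,Z)^{\beta t-n}|f|^t\,d\sigma$$
has a minimum at $g=e$. As $\beta t\ne n$, differentiating shows that $f$ is balanced.

Now (17) and $|\int f|\le1$ imply that $\Lambda_t\to1$ as $t\downarrow t_0$. This proves (16) for bounded functions, and hence in general by density.

**Equality.** Let $f$ be a maximizer for $t=t_0$, and put $d\varpi=|f|^{t_0}d\sigma$. We first show that
$$b(g)=\int\log j(g,Z)\,d\varpi(Z)$$
attains its minimum.

Write $j(g,Z)=|\det a|\det(1-Zw^t)$, with $\|w\|<1$. Then $j(g,Z)\le2^p|\det a|$. Applying this bound to $g^{-1}$, whose upper left block is $a^t$, gives $j(g,Z)\ge2^{-p}|\det a|^{-1}$.

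For each $w$ in the closed ball, $\det(1-Zw^t)$ is a nonzero analytic function on the connected manifold $S_q$. Its zero set is therefore $\varpi$-null. By compactness, there is $\eta>0$ such that
$$\varpi\{Z:\det(1-Zw^t)\le\eta\}\le\tfrac14\qquad\text{for all }\|w\|\le1 .$$
It follows that $b(g)\ge\frac12\log|\det a|-C$. So $b$ is proper and attains a minimum at some $g$.

Differentiate $b$ at $g$ using the cocycle identity. This gives $\int (Z^g)_{aj}\,d\varpi=0$, which says that the maximizer $\tilde f=T_\beta(g^{-1})f$ is balanced. By (17), $|\int\tilde f|\ge1=\|\tilde f\|_{t_0}$, so $\tilde f$ is constant. Thus $f$ is a multiple of $T_\beta(g)1$, that is, of $\det(1-Zw^t)^{-\beta}$. Conversely, all such functions give equality, by invariance.

**The trace inequality.** Now let $p\ge1$, and let $J:H_\alpha\to L^{n/\alpha}(S_q)$ be the trace map of Proposition 4. Its adjoint is
$$J^*f(z)=\int\det(1-zU^t)^{-\alpha}f(U)\,d\sigma(U).$$
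We have $\det(1-\theta ZU^t)\ge2^{-p}\det(1-ZU^t)$, because $|1-x|\le2|1-\theta x|$ for complex $|x|\le1$. Dominated convergence then gives $JJ^*=B_\alpha$. Hence $\|J\|^2=c_q(\alpha)$, which is (3).

Suppose $F\ne0$ gives equality in (3). Choose $f$ with $\|f\|_{n/\beta}=1$ and $\langle JF,f\rangle=\|JF\|_{n/\alpha}$. Then
$$\sqrt{c_q(\alpha)}\,\|F\|_\alpha=\langle F,J^*f\rangle_\alpha\le\|F\|_\alpha\|J^*f\|_\alpha\le\sqrt{c_q(\alpha)}\,\|F\|_\alpha .$$
So $f$ is extremal in (2), and $F$ is a multiple of $J^*f$. Conversely, if $f$ is extremal in (2), pairing $JJ^*f$ with $f$ shows that $J^*f$ is extremal in (3). ∎
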